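\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\widetilde{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\Homeo}{\mathrm{Homeo}_+(S^1)}
\newcommand{\Diff}{\mathrm{Diff}_+(S^1)}

\title{Deformation classes of foliated circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

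\begin{document}
\begin{abstract}
We determine the path components of the space of orientation preserving actions of a closed surface group of genus $g\geq 2$ on the circle. The actions with Euler number $e$ form exactly $n^{2g}+1$ path components if $2g-2=n|e|$ with $n\geq 2$, and a single path component for all other $|e|\leq 2g-2$. Thus the lower bound obtained by Bowden for diffeomorphisms, and by Mann for homeomorphisms, is an equality for homeomorphisms. It was previously not known whether the number of components is finite. In particular, every action with Euler number zero can be deformed to the trivial action.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\Gamma$. An oriented circle bundle over $\Sigma_g$ with a foliation transverse to its fibers is described by its holonomy. Classifying such foliated bundles up to deformation therefore amounts to finding the path components of the representation space $\Rep(\Gamma,\Homeo)$. The basic invariant is the Euler number $e$, which satisfies the Milnor--Wood inequality $|e|\leq 2g-2$ \cite{Wood}. We write $\Rep_e$ for the subspace on which it takes the value $e$.

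For finite dimensional structure groups the answer is classical. Let $G_n$ be the $n$-fold cover of $\PSL$, acting on the $n$-fold cover of the circle. We call a representation \emph{geometric} if it is a lift to some $G_n$ of a Fuchsian, that is discrete and faithful, representation. Its Euler number then satisfies $n|e|=2g-2$.

\begin{thm}[Goldman \cite{Gol}]\label{Goldman}
For $|e|\leq 2g-2$ the space $\Rep_e(\Gamma,\PSL)$ is non-empty and path connected. For $|e|=2g-2$ it consists of Fuchsian representations. If $n|e|=2g-2$, then $\Rep_e(\Gamma,G_n)$ has $n^{2g}$ path components.
\end{thm}

Bowden \cite{Bow} discovered that the Euler number does not classify deformations of smooth foliated bundles. Using contact structures, and independently using Anosov flows, he showed that $\Rep_e(\Gamma,\Diff)$ has at least $n^{2g}+1$ path components when $n|e|=2g-2$ and $n\geq 2$. He asked what happens for actions by homeomorphisms, and Mann proved that the lower bound persists.

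\begin{thm}[Mann \cite{Man}]\label{Mann}
If $n|e|=2g-2$ and $n\geq 2$, then $\Rep_e(\Gamma,\Homeo)$ has at least $n^{2g}+1$ connected components. The connected component of a geometric representation is its semi-conjugacy class.
\end{thm}

These results say nothing about how the remaining actions are distributed among components. Matsumoto \cite{Mat} showed that there are no remaining actions when $|e|=2g-2$, and Mann and Wolff \cite{MW} showed that only geometric actions give isolated points in the space of semi-conjugacy classes. But to our knowledge no upper bound for the number of components has been available for any $|e|<2g-2$. Finiteness is posed as an open question in \cite[Section 2.3]{Man2}, and the determination of the connected and path components as an open problem in \cite[Section 1.3]{MW}. Our main result solves this problem.

\begin{thmx}\label{main}
Let $|e|\leq 2g-2$. Every representation in $\Rep_e(\Gamma,\Homeo)$ can be joined by a path to a representation into $\PSL$ or to a geometric representation. The path components of $\Rep_e(\Gamma,\Homeo)$ coincide with its connected components, and their number is
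\[
\#\mathrm{Comp}(e)=\begin{cases} n^{2g}+1 & \text{if $2g-2=n|e|$ for an integer $n\geq 2$,}\\ 1 & \text{otherwise.}\end{cases}
\]
\end{thmx}

\noindent The new content is the first assertion, which gives the upper bound. The lower bound is Theorem \ref{Mann}. In total there are $4g-3+2\sum n^{2g}$ components, the sum being over the divisors $n\geq 2$ of $2g-2$. In genus two this gives $37$.

A representation is \emph{path-rigid} if its path component is a single semi-conjugacy class. Mann and Wolff \cite{MW} proved that a path-rigid representation with $e\neq 0$ is semi-conjugate to a geometric one, and left the case $e=0$ open.

\begin{corx}\label{zero}
Every action of $\Gamma$ on the circle with Euler number zero can be deformed to the trivial action. Consequently every path-rigid representation is semi-conjugate to a geometric one.
\end{corx}

For smooth actions, Theorem \ref{main} shows that Bowden's bound is the best that any invariant of topological deformations can give.

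\begin{corx}\label{smooth}
Every path component of $\Rep(\Gamma,\Homeo)$ contains a smooth representation. Two representations with the same Euler number, smooth or not, are joined by a path of actions by homeomorphisms provided that neither is semi-conjugate to a geometric representation.
\end{corx}

\noindent Our paths do in general leave the smooth category, and we do not determine the number of path components of $\Rep(\Gamma,\Diff)$ itself.

The proof has two parts. We first deform an arbitrary action until it is smooth on the complement of a non-separating curve whose holonomy is Morse--Smale, say with $n$ attracting periodic points. We then show that $n$ can be lowered, by deforming further and passing to another curve, unless $n=1$ or $n|e|=2g-2$.

No contact topology is used, but the second part is modelled on the classification of contact structures on circle bundles by Giroux \cite{Gir} and Honda \cite{Hon}, with $-n$ in the role of the twisting number. Several other ingredients have precedents. Commutator equations are treated as conjugacy problems in \cite{EHN}, and they are perturbed for actions on the line in \cite{ABR}. Step maps are central to the work of Calegari and Walker \cite{CW}. The effect of bending and twisting on periodic points is the main tool of \cite{MW}, and the arguments in Lemma \ref{curve} are close to theirs. Pushing unwanted holonomy along leaves is familiar from the construction of laminations (cf.\ \cite{Li}), and absorbing it in an infinite product of conjugates goes back to Anderson \cite{And}.

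\subsection*{Outline of paper:} Section \ref{background} introduces Morse--Smale representations, and in Section \ref{reduction} we find one in every path component. Section \ref{stairs} relates them to finite configurations of points on the circle. These are analysed in Section \ref{topology}, where the results above are proved.

\subsection*{Conventions:} We let $S^1=\R/\Z$ and $T(x)=x+1$. The group of increasing homeomorphisms of $\R$ commuting with $T$ is denoted by $\G$ and carries the uniform topology. An element of $\G$ is \emph{smooth} if it is a $C^\infty$-diffeomorphism. Points of $T$-invariant sets are counted modulo $1$, and $[u,v]=uvu^{-1}v^{-1}$. Path components are always those of $\Rep(\Gamma,\Homeo)$.

\section{Circle homeomorphisms and surface groups}\label{background}

We refer to \cite{Ghy} for standard facts on rotation numbers and minimal sets. The set $\G$ is convex and is closed under pointwise maxima and minima of pairs. By monotonicity, a sequence in $\G$ that converges on a dense set to an element of $\G$ converges uniformly.

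\subsection{Periodic points:}
Let $u\in\G$ have translation number $p/q$ in lowest terms. We put $u^\circ=T^{-p}u^q$ and let $\Per(u)\subseteq\R$ be the fixed point set of $u^\circ$. The components of $\R\setminus\Per(u)$ are the \emph{gaps} of $u$, and the \emph{sign} of a gap is the sign of $u^\circ-\id$ on it. Orbits of points and gaps are taken under the group $\langle u,T\rangle$. The stabiliser of a periodic point or of a gap is generated by $u^\circ$.

We call $u$ \emph{topologically Morse--Smale of order $n$} if it has $2n$ periodic points, $n\geq1$, and the signs of its gaps alternate. The periodic points are then alternately attracting and repelling. If in addition $u$ is smooth and $(u^\circ)'\neq 1$ on $\Per(u)$, then $u$ is \emph{Morse--Smale}. This last condition is $C^1$-open. A \emph{conjugacy} from $u$ to $v$ is an element $\kappa\in\G$ with $\kappa u\kappa^{-1}=v$.

\begin{lem}\label{conj}
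Let $u,v$ be topologically Morse--Smale with the same order and translation number.
\begin{enumerate}
\item Every increasing bijection $\Per(u)\to\Per(v)$ that matches attracting points extends to a conjugacy, and the set of such extensions is path connected. If $u$ and $v$ are smooth, then some extension is a smooth diffeomorphism on each gap.
\item Let $u_t,v_t$ be paths of topologically Morse--Smale maps of constant order starting at $u,v$. Then every conjugacy from $u$ to $v$ is the initial point of a path of conjugacies from $u_t$ to $v_t$.
\end{enumerate}
\end{lem}
\begin{proof}
The bijection commutes with $T$ and intertwines $u$ and $v$, since on both sides these maps shift the ordered set of periodic points by the same amounts. It also preserves the signs of gaps. Choose one gap $J$ of $u$ in each orbit and a point $x_J\in J$. An extension $\kappa$ is freely and uniquely determined by the points $\kappa(x_J)$ in the corresponding gaps of $v$, together with its restrictions to the intervals between $x_J$ and $u^\circ(x_J)$. We rescale these restrictions affinely to increasing homeomorphisms of $[0,1]$ and call the resulting data the \emph{parameters} of $\kappa$.

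The value of $\kappa$ at a point of a gap is computed from the parameters by applying $u^{\pm1},v^{\pm1},T^{\pm1}$ finitely often. It therefore depends continuously on $u$, $v$, the $x_J$ and the parameters. The parameters range over a convex set, and in the smooth case we may choose them smooth with matching germs at the two ends of each interval. This proves (1).

Attracting and repelling periodic points cannot be removed by a $C^0$-small perturbation. In (2) their number is constant, so they move continuously and the translation numbers are constant. We move the points $x_J$ and $\kappa(x_J)$ along with their gaps and keep the homeomorphisms of $[0,1]$ fixed.
\end{proof}

\subsection{Markings:}
Put $m=2g-1$, so that $m$ is odd and $m\geq 3$. Identifying opposite sides of a $4g$-gon gives the presentation
\[\Gamma=\langle a_1,\dots,a_m,h\mid a_1\cdots a_m\,h=h\,a_m\cdots a_1\rangle.\]
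A \emph{marking} is the image of this system of generators under an orientation preserving automorphism of $\Gamma$. Given a marking, we describe a representation by a tuple of lifts $(a_1,\dots,a_m,h)$ in $\G$. With a suitable sign convention, a tuple defines a representation with Euler number $e$ if and only if
\begin{equation}\label{relation}
hfh^{-1}=\hat f,\qquad\text{where}\quad f=a_m\cdots a_1,\quad \hat f=T^{-e}a_1\cdots a_m .
\end{equation}
We also write $f$ for the element $a_m\cdots a_1$ of $\Gamma$.

Any generator can take the place of $h$. Indeed, for $1\leq i\leq m$ equation \eqref{relation} is equivalent to $a_i\varphi_ia_i^{-1}=\psi_i$, where
\begin{equation}\label{shifted}
\varphi_i=a_{i+1}\cdots a_m\,h\,a_1^{-1}\cdots a_{i-1}^{-1},\qquad
\psi_i=T^e a_{i-1}^{-1}\cdots a_1^{-1}\,h\,a_m\cdots a_{i+1}
\end{equation}
do not involve $a_i$. Rotating the polygon gives the \emph{$i$-th shifted marking}
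\[(a_{i+1},\dots,a_m,h,a_1^{-1},\dots,a_i^{-1}),\]
for which $T^{-e}\psi_i$ and $T^{-e}\varphi_i$ play the roles of $f$ and $\hat f$.

An element of $\Gamma$ is \emph{non-separating} if its conjugacy class is represented by a non-separating simple closed curve. The orientation preserving automorphisms act transitively on such elements \cite[Section 1.3]{FM}. The elements $f$, $h$ and $a_i\cdots a_mh$ are non-separating, since they are represented by sides or diagonals of the polygon and are non-zero in homology.

\begin{defn}
A representation is \textbf{Morse--Smale of order $n$} with respect to a marking if $a_1,\dots,a_m$ are smooth and $f,\hat f$ are Morse--Smale of order $n$. No regularity is required of $h$. If no marking is specified, we mean that this holds for some marking.
\end{defn}

We say that $a_1,\dots,a_m$ are in \emph{general position} if
\begin{equation}\label{general}
a_{i-1}\cdots a_1\Per(f)\ \cap\ a_{i+1}\cdots a_m\Per(\hat f)=\emptyset\qquad\text{for } 1\leq i\leq m.
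\end{equation}
These two sets consist of the points at which $a_i$ is applied along the periodic orbits of $f$ and of $\hat f$ respectively.

\begin{lem}\label{genpos}
Let $a_1,\dots,a_m$ be smooth and suppose that $f$ and $\hat f$ are Morse--Smale, but not necessarily conjugate. Then general position can be achieved by an arbitrarily $C^1$-small smooth perturbation.
\end{lem}
\begin{proof}
The finitely many periodic points move continuously under perturbations, so it suffices to remove one coincidence at a time. Suppose that the two sets in \eqref{general} share a point. Read indices modulo $m$ and replace $a_{i+1}$ by $a_{i+1}+s$. The point has continuations $u(s)$ and $v(s)$ in the first and second set, each of which is a hyperbolic fixed point of a word in the $a_l$ and $T$. Implicit differentiation gives
\[u'(0)=\frac{A}{1-\lambda},\qquad v'(0)=\frac{B}{1-\mu}.\]
Here $A,B$ and the multipliers $\lambda,\mu$ are polynomials in the derivatives of the $a_l$ at the finitely many points of $S^1$ visited by the two orbits.

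Neither $\lambda$ nor $\mu$ has a constant term. In the word fixing $v$ the last generator to be applied is $a_{i+1}$, so $B$ has constant term $1$. In the word fixing $u$ it is $a_{i-1}$, and $i-1\not\equiv i+1$ since $m\geq 3$, so $A$ has no constant term. Hence the polynomial $A(1-\mu)-B(1-\lambda)$ is non-zero. Its variables can be changed independently by small perturbations that preserve the two orbits. After such a perturbation $u'(0)\neq v'(0)$, and any small $s\neq 0$ removes the coincidence.
\end{proof}

\noindent By Lemma \ref{conj} a Morse--Smale representation can thus be put in general position without changing its order or its path component.

\section{Deformations to Morse--Smale representations}\label{reduction}

The goal of this section is the following.

\begin{thm}\label{existMS}
Every path component contains a Morse--Smale representation.
\end{thm}

\noindent We first select a suitable action and curve. We then approximate the action by Morse--Smale representations, and finally we turn the approximation into a path.

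\begin{lem}\label{curve}
Let $\cP$ be a path component that does not contain the trivial representation. Then $\cP$ contains a minimal action in which some non-separating element acts with rational rotation number and infinite order.
\end{lem}
\begin{proof}
Suppose that an action has a finite orbit. As $\G$ is path connected, we may conjugate this orbit to $\frac1r\Z$. Shrink the action on each interval $[\frac jr,\frac{j+1}r]$ affinely to $[\frac jr,\frac{j+t}r]$ and extend it by translations. As $t\to0$ we reach an action by rotations, which can be deformed to the trivial one. Hence no action in $\cP$ has a finite orbit.

If $\rho\in\cP$ is not minimal, then collapsing the complementary intervals of its minimal Cantor set gives a monotone map $\pi$ and a minimal action $\rho'$ with $\pi\rho=\rho'\pi$. The conjugates of $\rho$ by $(1-t)\id+t\pi$ converge to $\rho'$ as $t\to1$. Thus this \emph{minimal model} also lies in $\cP$.

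Now let $\rho\in\cP$ be minimal and suppose that $f$ does not have the required properties. Then $f$ is conjugate to a rotation or has a minimal Cantor set $K$. We claim that in both cases some non-separating element has a fixed point on $S^1$ for some action in $\cP$.

In the first case $f$ lies in a transitive circle group $\{\kappa_t\}$. Replacing $h$ by $h\kappa_t$ preserves \eqref{relation}, and $h\kappa_t$ has a fixed point for some $t$. In the second case $K$ is not invariant under $\Gamma$. The elements $a_i\cdots a_mh$ with $1\leq i\leq m+1$ generate $\Gamma$, so some $w$ among them and their inverses maps a small closed interval $V$ centred at a point of $K$ into a component $J$ of $S^1\setminus K$. The intervals $f^l(J)$ have lengths tending to zero and accumulate at every point of $K$. Hence $f^lw(V)\subseteq V$ for some $l$, and $f^lw$ has a fixed point. This element is non-separating, as it is conjugate to the image of $w$ under one of the automorphisms $h\mapsto hf^{\pm l}$ fixing the $a_i$. This proves the claim.

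The fixed point survives in the minimal model. If the element acts non-trivially there, then it has infinite order and we are done. Otherwise complete it to a standard system of generators. The generator $b$ with which it shares a commutator can then be varied freely, and we deform $b$ to a homeomorphism with exactly one fixed point. In the new minimal model $b$ still has a fixed point. It has infinite order, because it has an infinite orbit in the minimal set, on which the collapsing map is at most two-to-one.
\end{proof}

\begin{lem}[Approximation]\label{approx}
Let $\rho=(a_1,\dots,a_m,h)$ be a representation for which $f$ has rational translation number, and let $x_*\in\Per(f)$. Then $\rho$ is a limit of representations $\rho_\nu$ that are Morse--Smale for the same marking, such that the corresponding maps $f_\nu$ have the translation number of $f$ and have periodic points converging to $x_*$.
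\end{lem}
\begin{proof}
Fix $\epsilon>0$. Choose a finite union $S\ni x_*$ of periodic orbits of $f$ such that each component $J$ of $\R\setminus S$ is a gap of $f$ or satisfies $|h(J)|<\epsilon$. We call the components of the first kind \emph{large}. We will construct representations $\rho_\nu$ with $a_{i,\nu}\to a_i$ and $\limsup\|h_\nu-h\|\leq\epsilon$ that have all the other properties. A diagonal argument then gives the lemma. All perturbations below are chosen to tend to zero with $\nu$.

\medskip
\textbf{Step 1: Smoothing.} Approximate $a_i$ by smooth maps $a_{i,\nu}$ that agree with it on the finite set $a_{i-1}\cdots a_1S\cup a_{i+1}\cdots a_mhS$. Then $f_\nu=f$ on $S$ and $\hat f_\nu=\hat f$ on $hS$. Multiplying the derivative of $a_{1,\nu}$ on its finite set by a generic constant makes all these periodic orbits hyperbolic.

Next replace $a_{1,\nu}$ by $a_{1,\nu}+s$. The return maps $f_\nu^\circ$ and $\hat f_\nu^\circ$ have positive derivative in $s$, so by Sard's theorem $f_\nu$ and $\hat f_\nu$ are Morse--Smale for almost every small $s$. Finally apply Lemma \ref{genpos}. The hyperbolic orbits near $S$ and $hS$ persist throughout, and so does the translation number.

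\medskip
\textbf{Step 2: Splitting orbits.} By changing $a_{1,\nu}$ on an arbitrarily short interval about a periodic point of $f_\nu$, we can split its orbit into three nearby hyperbolic orbits. By general position this does not change $\hat f_\nu^\circ$ on a fixed neighbourhood of $\Per(\hat f_\nu)$. Outside that neighbourhood $|\hat f_\nu^\circ-\id|$ is bounded away from zero, so $\hat f_\nu$ acquires no new periodic points. General position is preserved. In the same way we can split an orbit of $\hat f_\nu$ without affecting the periodic points of $f_\nu$.

\medskip
\textbf{Step 3: Matching gaps.} Split the orbits near $S$ and $hS$ once. This creates a short positive gap of $f_\nu$ near each $z\in S$ and one of $\hat f_\nu$ near $h(z)$, and we mark these gaps. For each large $J$ we also mark the gaps of $f_\nu$ and $\hat f_\nu$ that converge to $J$ and $h(J)$. For large $\nu$ the two families of marked gaps are in an equivariant bijection that preserves order and signs.

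Consider the cluster of periodic points between two consecutive marked gaps. It is non-empty, and the parity of its cardinality is determined by the two signs. An orbit meets it at most once, since an element of $\langle f_\nu,T\rangle$ preserving a cluster is a power of $f_\nu^\circ$, and likewise for $\hat f_\nu$. Splitting an orbit therefore adds two points to each cluster in one orbit of clusters. After further splittings corresponding clusters have equal cardinality. Lemma \ref{conj} now gives a conjugacy $h_\nu$ from $f_\nu$ to $\hat f_\nu$ that matches the marked gaps.

On the orbits of large components we give $h_\nu$ the same parameters as $h$, so that $h_\nu\to h$ pointwise there. A point $x$ in any other component $(z,z')$ of $\R\setminus S$ eventually lies between the short marked gaps near $z$ and $z'$. Then $h_\nu(x)$ lies between those near $h(z)$ and $h(z')$. Hence $\limsup|h_\nu(x)-h(x)|\leq\epsilon$ for all $x\notin S$, and by monotonicity this bound is uniform.
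\end{proof}

\subsection*{Correcting the relation:} For the next lemma we complete $f$ to a standard system of generators $\alpha_1,\beta_1,\dots,\alpha_{g-1},\beta_{g-1},b,f$ with $[b,f]=\prod[\alpha_j,\beta_j]$. For a given representation $\rho$, lifts of these generators satisfy $\delta=\id$, where
\[\delta=b^{-1}c\,f\,b\,f^{-1},\qquad c=T^{e'}\prod_{j=1}^{g-1}[\alpha_j,\beta_j]\]
and $e'$ is an integer that we now fix. We regard $\delta$ as a function on the space $\G^{2g}$ of all tuples and call it the \emph{defect}.

\begin{lem}\label{defect}
Let $\rho$ be minimal, let $P$ be a periodic orbit of $f$ and let $Q\neq\R$ be closed and $T$-invariant. Then there is a continuous map $\Pi$ from a neighbourhood of $\rho$ in $\G^{2g}$ to $\G^{2g}$ such that:
\begin{enumerate}
\item $\Pi(\omega)=\omega$ whenever $\omega$ has trivial defect;
\item the defect of $\Pi(\omega)$ is the identity on a fixed neighbourhood of $Q$;
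\item the $f$-coordinates of $\omega$ and $\Pi(\omega)$ agree on a fixed neighbourhood of $P$.
\end{enumerate}
\end{lem}
\begin{proof}
All subsets of $\R$ in this proof are $T$-invariant.

\medskip
\textbf{Step 1: Moving the defect.} Each generator occurs in $\delta$ twice, with opposite exponents. Write $\delta=AwBw^{-1}C$, where $w$ is the generator or its inverse, and put $\sigma=(Aw)B(Aw)^{-1}$. We call the words $\sigma^{\pm1}$ \emph{transfers}. For $d\in\G$, replacing $w$ by $A^{-1}dAw$ changes $\delta$ to $[d,\sigma]\delta$, and it changes $w$ only on $(Aw)^{-1}(\supp d)$. Apply this with $d^{-1}$, respectively $\sigma^{-1}d\sigma$, in place of $d$. We see that if $s$ is a transfer and $\supp d$ is disjoint from $s(\supp d)$, then we can achieve the change
\begin{equation}\label{move}
\delta\longmapsto (sds^{-1})\,d^{-1}\delta .
\end{equation}
The new tuple depends continuously on $d$ and on the old tuple, and equals the old one if $d=\id$.

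At $\rho$ the transfer $\sigma$ belonging to $b$ equals $f$, and the one belonging to $f$ equals $\sigma_f=fbf^{-1}$, with $Aw=fb^{-1}$. Those of $\alpha_j$ and $\beta_j$ are the conjugates of $\beta_j$ and $\alpha_j^{-1}$ by $b^{-1}[\alpha_1,\beta_1]\cdots[\alpha_{j-1},\beta_{j-1}]\alpha_j\beta_j$. By induction on $j$, the transfers other than $\sigma_f^{\pm1}$ together with $T$ generate the group
\[H=\langle T,\ f,\ b^{-1}\alpha_jb,\ b^{-1}\beta_jb\ \mid\ 1\leq j\leq g-1\rangle .\]
Together with $\sigma_f$ they generate all lifts of $\rho(\Gamma)$.

Put $E=fb^{-1}P$, so that $\sigma_fE=P$. Let $E_s=E$ for the transfer $s=\sigma_f$, let $E_s=P$ for $s=\sigma_f^{-1}$, and let $E_s=\emptyset$ for the others. If $d$ is supported in a fixed closed set disjoint from $E_s$ and the tuple is close to $\rho$, then the move \eqref{move} does not alter $f$ on a fixed neighbourhood of $P$.

\medskip
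\textbf{Step 2: Induction.} Call a closed set \emph{admissible} if the conclusion of the lemma holds for it. The empty set is admissible. Let $s$ be a transfer, evaluated at $\rho$. We claim that a closed set $Q$ is admissible as soon as
\[Q'=Q\cap(s^{-1}Q\cup E_s)\]
is. Let $\Pi'$ be a map for $Q'$, and let $O$ be an open neighbourhood of $Q'$ on which it makes the defect trivial. The closed set $Q\setminus O$ is disjoint from $E_s$, and its image under $s$ is disjoint from $Q$. It therefore has a closed neighbourhood $V$, disjoint from $E_s$, such that $sV$ has a closed neighbourhood $W$ disjoint from $Q\cup V$.

Put $\chi(x)=\frac12\operatorname{dist}(x,\R\setminus V)$, so that $\id\pm\chi\in\G$. For $\omega$ near $\rho$ let $\delta$ be the defect of $\Pi'(\omega)$, and set
\[d=\max\bigl(\id-\chi,\ \min(\delta,\ \id+\chi)\bigr)\in\G .\]
Then $d$ is supported in $V$, and $d=\delta$ wherever $|\delta-\id|\leq\chi$. For $\omega$ close enough to $\rho$ this equality holds on $O$ and on a fixed neighbourhood of $Q\setminus O$, and the transfer $s$ evaluated at $\Pi'(\omega)$ maps $V$ into $W$. Define $\Pi(\omega)$ by applying \eqref{move} to $\Pi'(\omega)$. Since $sds^{-1}$ is supported in $W$, the new defect is the identity on a fixed neighbourhood of $Q$. Properties (1) and (3) follow from Step 1, and the claim is proved.

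\medskip
\textbf{Step 3: Termination.} Starting from $Q_0=Q$, define $Q_{l+1}=Q_l'$, where $s$ runs cyclically through all transfers. By compactness of the circle it suffices to show that $Q_\infty=\bigcap Q_l$ is empty. We have $s(Q_\infty\setminus E_s)\subseteq Q_\infty$ for every $s$. As $E$ and $P$ are finite, the accumulation points of $Q_\infty$ form a proper closed $\rho$-invariant set. By minimality there are none, so $Q_\infty$ is finite.

The set $Q_\infty$ is $H$-invariant, and $\sigma_f$ maps $Q_\infty\setminus E$ bijectively onto $Q_\infty\setminus P$. Hence $Q_\infty\cap E$ and $Q_\infty\cap P$ have the same cardinality. Now $H$ contains $T$, $f$ and $b^{-1}fb=(b^{-1}cb)^{-1}f$, so each of $P$ and $E$ lies in a single $H$-orbit. Thus $Q_\infty$ contains both of them or is disjoint from both. In either case it is $\sigma_f$-invariant. It is then a finite $\rho$-invariant set, and so it is empty.
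\end{proof}

\begin{proof}[Proof of Theorem \ref{existMS}]
The trivial representation becomes Morse--Smale if we deform $a_1$ to a hyperbolic M\"obius transformation. By Lemma \ref{curve} we may therefore start with a minimal action $\rho$ and a marking for which $f$ has rational translation number $p/q$ and has a gap $J$. Replacing the chosen element of $\Gamma$ by its inverse if necessary, we may assume that $J$ is positive. Let $x_*$ be the right endpoint of $J$ and $P$ its orbit. Choose $x_0<x_1<f^\circ(x_0)$ in $J$, put $I=(x_0,x_1)$, and let $\Pi$ be given by Lemma \ref{defect} for $Q=\R\setminus(I+\Z)$.

Let $\rho_\nu\to\rho$ be given by Lemma \ref{approx}. The first periodic point of $f_\nu$ to the right of $x_0$ converges to $x_*$, and its orbit converges to $P$. After conjugating $\rho_\nu$ by smooth maps tending to the identity, we may assume that $u=f_\nu$ satisfies
\begin{equation}\label{attract}
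u=f\ \text{ on } P,\qquad T^{-p}u^q>\id\ \text{ on }[x_0,x_*).
\end{equation}

Join $\rho$ to $\rho_\nu$ by a path $\omega_t$ in $\G^{2g}$ as follows. The $f$-coordinate goes linearly from $f$ to $\max(f,f_\nu)$ and then linearly to $f_\nu$, and all other coordinates are linear. The $f$-coordinate agrees with $f$ on $P$ and always dominates $f$ or $f_\nu$, so it satisfies \eqref{attract}. These paths shrink to $\rho$ as $\nu\to\infty$. Hence for large $\nu$ the path $\Pi(\omega_t)$ is defined, joins $\rho$ to $\rho_\nu$, and is as close to $\rho$ as we wish. We use the subscript $t$ for its coordinates and its defect. Note that $\delta_t$ is the identity outside $I+\Z$.

For large $\nu$ the maps $f_t$ still satisfy \eqref{attract}. On $P$ and on some fixed interval $[x_2,x_*)$ this follows from property (3) of $\Pi$, and on $[x_0,x_2]$ it follows from closeness to $f$. Closeness also gives $f_t^\circ(x_0)>x_1$. Consequently the intervals $f_t^j(I)$ with $j\geq0$ are pairwise disjoint modulo $1$. The points $(f_t^\circ)^l(x_0)$ increase to $x_*$, uniformly in $t$ by Dini's theorem, so the lengths of these intervals tend to zero uniformly in $t$. Thus
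\[\kappa_t=\prod_{j\geq0}f_t^j\,\delta_t\,f_t^{-j}\]
is a continuous path in $\G$, with $\kappa_0=\kappa_1=\id$. It satisfies $\kappa_t=\delta_tf_t\kappa_tf_t^{-1}$, that is
\[\kappa_tf_t\kappa_t^{-1}=\delta_tf_t=b_t^{-1}c_tf_tb_t .\]
Replacing $b_t$ by $b_t\kappa_t$ therefore makes the defect trivial. This gives a path of representations from $\rho$ to the Morse--Smale representation $\rho_\nu$.
\end{proof}

\section{Staircases and configurations}\label{stairs}

In a Morse--Smale representation we can twist $h$ until its graph is close to a staircase. The dynamics of the maps \eqref{shifted} are then governed by finitely many points. In this section the Euler number $e$ and a marking are fixed.

\subsection{Staircases:}
An \emph{$n$-chain} is a strictly increasing sequence $x=(x_j)_{j\in\Z}$ with $x_{j+n}=x_j+1$. We use the same letter for the underlying set. Two $n$-chains \emph{interlace} if they are disjoint and their points alternate. The \emph{staircase} of two $n$-chains $x,y$ is the curve
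\[C=\bigcup_{j}\ \bigl([x_{j-1},x_j]\times\{y_j\}\bigr)\cup\bigl(\{x_j\}\times[y_j,y_{j+1}]\bigr)\subset\R^2 .\]

We parametrise both staircases and graphs of elements of $\G$ by the sum of the coordinates, as $s\mapsto(\xi(s),s-\xi(s))$. We write $h_\nu\to C$ if $\xi_{h_\nu}\to\xi_C$ uniformly. The convergence is \emph{smooth} at a point of $C$ other than a corner if it is $C^1$-convergence near the corresponding parameter. On a horizontal segment this means that the derivative of $h_\nu$ tends to zero uniformly near the point. On a vertical segment it means the same for $h_\nu^{-1}$.

There are smooth $h_\nu$ that converge to $C$ smoothly away from the corners: mollify $\xi_C$ and average it with $s/2$, giving the latter a small weight. We \emph{interpolate} between two elements of $\G$ by taking convex combinations of their functions $\xi$. Interpolation preserves both kinds of convergence.

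Let $D\in\G$ be smooth with $Dy\cap x=\emptyset$. The \emph{test points} of $D$ are the points of $C$ whose first coordinate lies in $Dy$ or whose second coordinate lies in $D^{-1}x$. None of them is a corner.

\begin{lem}\label{steep}
Let $D_\nu$ be smooth and converge to $D$ in the $C^1$-topology, and let $h_\nu\to C$, smoothly at the test points of $D$. For large $\nu$ the map $h_\nu D_\nu$ is topologically Morse--Smale, and it is Morse--Smale if $h_\nu$ is smooth. Its order $n'$ depends only on $D,x,y$. If $Dy$ and $x$ interlace, then $n'=n$, the attracting points converge to $y$ and the repelling points converge to $D^{-1}x$. Otherwise $n'<n$.
\end{lem}
\begin{proof}
Define $\theta\colon\Z\to\Z$ by $Dy_j\in(x_{\theta(j)-1},x_{\theta(j)})$. This map is non-decreasing and descends to $\Z/n$. Choose small pairwise disjoint closed intervals $Y_j$ about $y_j$ and $X_j$ about $D^{-1}x_j$. For large $\nu$ the map $h_\nu D_\nu$ sends the complement of $\bigcup X_j$ into $\bigcup Y_j$. It maps $Y_j$ into the interior of $Y_{\theta(j)}$ with derivative less than $1$, and its inverse has derivative less than $1$ near each $X_j$.

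Each periodic point of $\theta$ in $\Z/n$ therefore gives exactly one periodic point in the corresponding $Y_j$, and it is attracting. Every other periodic orbit stays in $\bigcup X_j$ and is repelling. Hence $h_\nu D_\nu$ is topologically Morse--Smale, it is Morse--Smale if it is smooth, and $n'$ is the number of periodic points of $\theta$ in $\Z/n$. This number is $n$ exactly when $\theta$ is bijective, which means that $Dy$ and $x$ interlace. In that case the $X_j$ and $Y_j$ alternate, so each contains exactly one periodic point.
\end{proof}

\subsection{Configurations:}
\begin{defn}
A \textbf{configuration} of order $n$ is a tuple $\bc=(a_1,\dots,a_m,x,y)$ of smooth maps $a_i\in\G$ and $n$-chains $x,y$ such that, for some $k\in\Z$ and all $j$,
\[f(x_j)=x_{j+k},\qquad \hat f(y_j)=y_{j+k}.\]
Put $L_i=a_i\cdots a_1x$ and $R_i=a_{i+1}\cdots a_my$ for $0\leq i\leq m$. We say that $\bc$ is \textbf{interlaced at $i$} if $L_{i-1}$ and $R_i$ interlace.
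\end{defn}

We topologise configurations using the $C^1$-topology on the $a_i$. Put
\[D_i=a_1^{-1}\cdots a_{i-1}^{-1}\,a_{i+1}\cdots a_m,\qquad
\hat D_i=fD_i\hat f^{-1}=T^ea_m\cdots a_{i+1}\,a_{i-1}^{-1}\cdots a_1^{-1}.\]
For any $h$, the maps $\varphi_i$ and $\psi_i$ are the conjugates of $hD_i$ and $h\hat D_i$ by the smooth maps $a_{i+1}\cdots a_m$ and $a_{i-1}^{-1}\cdots a_1^{-1}$ respectively. The three pairs of sets $(L_{i-1},R_i)$, $(x,D_iy)$ and $(x,\hat D_iy)$ are images of one another under elements of $\G$. So Lemma \ref{steep} applies to both $\varphi_i$ and $\psi_i$ when $L_{i-1}\cap R_i=\emptyset$.

Suppose that $\bc$ is interlaced at $1$. A \emph{realisation} of $\bc$ is a sequence of representations $(a_{1,\nu},\dots,a_{m,\nu},h_\nu)$ with Euler number $e$ such that:
\begin{itemize}
\item[(R1)] for $i\geq2$ the $a_{i,\nu}$ are smooth and converge to $a_i$ in the $C^1$-topology;
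\item[(R2)] $h_\nu\to C$, smoothly at the test points of $D_1$ and $\hat D_1$;
\item[(R3)] for large $\nu$ and each $z\in R_1$, the map $a_{1,\nu}$ takes the attracting periodic point of $\varphi_1$ near $z$ to that of $\psi_1$ near $a_1(z)$.
\end{itemize}
Condition (R3) makes sense by Lemma \ref{steep}. Indeed, under (R1) and (R2) both $\varphi_1$ and $\psi_1$ are eventually topologically Morse--Smale of order $n$, with attracting points converging to $R_1$ and to $a_1R_1=y$. Their translation numbers also agree. For $\theta$ is a shift $j\mapsto j+l$, the shift is the same for $D_1$ and $\hat D_1=fD_1\hat f^{-1}$, and the translation number is $l/n$.

\begin{lem}\label{realise}
Let $\bc$ be a configuration of order $n$ that is interlaced at $1$. Then $\bc$ has a realisation whose terms are Morse--Smale of order $n$ for the first shifted marking. There is a path component $\cP(\bc)$ that contains all but finitely many terms of every realisation, and $\cP(\bc)$ is a locally constant function of $\bc$.
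\end{lem}
\begin{proof}
For the first claim keep $a_2,\dots,a_m$ fixed, take smooth $h_\nu$ converging to $C$ smoothly away from the corners, and obtain $a_{1,\nu}$ from Lemma \ref{conj}(1). We call such a realisation \emph{standard}.

Given two realisations, join the maps $a_2,\dots,a_m$ of their $\nu$-th terms linearly and join the maps $h$ by interpolation. Any choice of one point on each of these paths gives a sequence satisfying (R1) and (R2). Hence for large $\nu$ the conclusion of Lemma \ref{steep} holds along the whole path. Lemma \ref{conj}(2) continues $a_{1,\nu}$ to a path of conjugacies from $\varphi_1$ to $\psi_1$. By (R3) its endpoint agrees on $\Per(\varphi_1)$ with the conjugacy of the second realisation, so the two are joined by Lemma \ref{conj}(1). Thus the $\nu$-th terms lie in the same path component for large $\nu$. Comparing a realisation $(\rho_\nu)$ with $(\rho_{\nu+1})$ shows that this component is eventually constant.

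Finally let $\bc_\mu\to\bc$. For each $\mu$ choose a sufficiently late term, lying in $\cP(\bc_\mu)$, of a standard realisation of $\bc_\mu$. These terms form a realisation of $\bc$, so $\cP(\bc_\mu)=\cP(\bc)$ for large $\mu$.
\end{proof}

Now let $\rho=(a_1,\dots,a_m,h)$ be Morse--Smale of order $n$. Let $x$ be the chain of repelling periodic points of $f$, and let $y_j$ be the image under $h$ of the attracting point between $x_{j-1}$ and $x_j$. Then $y$ is the chain of attracting periodic points of $\hat f$, and $\bc(\rho)=(a_1,\dots,a_m,x,y)$ is a configuration.

\begin{prop}[Twisting]\label{twist}
Let $\rho$ be Morse--Smale of order $n$ and in general position.
\begin{enumerate}
\item If $\bc(\rho)$ is interlaced at $1$, then $\rho\in\cP(\bc(\rho))$.
\item If there is an $i$ at which $\bc(\rho)$ is not interlaced, then the path component of $\rho$ contains a Morse--Smale representation of order less than $n$.
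\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{conj}(1) we may assume that $h$ is a smooth diffeomorphism on each gap of $f$. By the same lemma we stay in the path component of $\rho$ if we replace $h$ by
\[h_\nu=(\hat f^\circ)^\nu h=h(f^\circ)^\nu .\]
On $(x_{j-1},x_j)$ these maps converge to $y_j$, so $h_\nu\to C$. The derivatives of the iterates of a diffeomorphism tend to zero locally uniformly on the basin of a hyperbolic attracting fixed point. Hence $h_\nu'\to0$ locally uniformly off $\Per(f)$, and $(h_\nu^{-1})'\to0$ locally uniformly off $\Per(\hat f)$. General position says that $D_i\Per(\hat f)$ is disjoint from $\Per(f)$, and the same then holds for $\hat D_i\Per(\hat f)$. So the convergence is smooth at the test points of all $D_i$ and $\hat D_i$.

In case (1) the sequence $(a_1,\dots,a_m,h_\nu)$ is thus a realisation of $\bc(\rho)$. In case (2) interpolate from $h_\nu$ to smooth maps that converge to $C$ smoothly away from the corners. By Lemma \ref{steep}, for large $\nu$ the maps $\varphi_i$ and $\psi_i$ are topologically Morse--Smale of constant order $n'<n$ along the whole interpolation, and they are Morse--Smale at its end. Lemma \ref{conj}(2) continues $a_i$ as a conjugacy between them. We arrive at a representation that is Morse--Smale of order $n'$ for the $i$-th shifted marking.
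\end{proof}

\section{Topology of the space of representations}\label{topology}

\subsection{Normal forms:}
Let $\bc$ be a configuration of order $n$ that is interlaced at every $i$. As sets $L_m=L_0$ and $R_m=R_0$, so we may read the indices of $L$ and $R$ modulo $m$. The map $a_i$ takes the interlacing pair $(L_{i-1},R_i)$ to $(L_i,R_{i-1})$. Put
\[Z_l=L_l\ \text{ for $l$ even},\qquad Z_l=R_l\ \text{ for $l$ odd}.\]
Since $m$ is odd, $Z_0,\dots,Z_{2m-1}$ lists each $L_i$ and each $R_i$ once, and $Z_{l-1}$ interlaces $Z_l$ for every $l$. Put $z_{0,j}=x_j$ and let $z_{l,j}$ be the first point of $Z_l$ to the right of $z_{l-1,j}$. Then
\begin{equation}\label{points}
z_{l-1,j}<z_{l,j}<z_{l-1,j+1},\qquad z_{l,j+n}=z_{l,j}+1,\qquad z_{l+2m,j}=z_{l,j+r}
\end{equation}
for an integer $r$, and the inequalities force $0<r<2m$. For each $i$ let $l\in[1,2m]$ be the odd number congruent to $i$ modulo $m$. Then there is an integer $k_i$ with
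\begin{equation}\label{maps}
a_i(z_{l-1,j})=z_{l+m,\,j+k_i},\qquad a_i(z_{l,j})=z_{l+m-1,\,j+k_i+1}.
\end{equation}
Finally $y_j=z_{m,j+k_0}$ for an integer $k_0$.

Fix the integers $n,r,k_0,\dots,k_m$. They determine how $f$ and $\hat f$ shift the labels of $x$ and $y$. So any points satisfying \eqref{points}, together with any smooth maps satisfying \eqref{maps}, again form a configuration that is interlaced at every $i$. The systems of points form a convex set. The conditions \eqref{maps} prescribe increasing maps of discrete sets, so smooth solutions exist, form a convex set, and can be chosen continuously along any path of points. Hence these configurations form a path connected set, on which $\cP(\bc)$ is constant by Lemma \ref{realise}. In particular, without changing $\cP(\bc)$ we may assume that
\begin{equation}\label{normal}
z_{l,j}=\frac{j+t_1+\dots+t_l}{n},
\end{equation}
where $(t_l)$ is any $2m$-periodic sequence in $(0,1)$ with $t_1+\dots+t_{2m}=r$.

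The choice $t_l=r/2m$ gives the \emph{symmetric normal form}. In this form $a_i$ moves the points of $R_i$ further than those of $L_{i-1}$ by $(1-r/m)/n$. On the other hand $a_1\cdots a_m$ moves the points of $y$ by $k/n+e$, while $a_m\cdots a_1$ moves those of $x$ by $k/n$. Summing over $i$ we obtain
\begin{equation}\label{euler}
ne=m-r .
\end{equation}
Thus $n|e|\leq 2g-2$, with equality exactly when $r=1$ or $r=2m-1$.

\subsection{Minimal orders:}
Let $\cP_e$ denote the path component containing the path connected set $\Rep_e(\Gamma,\PSL)$.

\begin{prop}\label{one}
Every Morse--Smale representation of order $1$ and Euler number $e$ lies in $\cP_e$.
\end{prop}
\begin{proof}
Fix the marking. Disjoint $1$-chains interlace, so in general position the configuration of such a representation is interlaced at every $i$, and $r=m-e$ by \eqref{euler}. Changing the lifts of $a_1,\dots,a_m$ and $h$ changes $k_1,\dots,k_m$ and $k_0$ by arbitrary integers. By Proposition \ref{twist}(1), all such representations for this marking therefore lie in one path component. It remains to find one with values in $\PSL$.

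Take the symmetric normal form and identify $S^1$ with the unit circle. By \eqref{maps} the map $a_i$ sends the endpoints of an arc of relative length $r/2m$ to those of an arc of relative length $1-r/2m$. We can do this by a M\"obius transformation with derivative $2$ at the point of $L_{i-1}$. The two chords have equal length, so the identity $|a(u)-a(v)|^2=|a'(u)||a'(v)||u-v|^2$ shows that its derivative at the point of $R_i$ is $1/2$. Then $f$ and $\hat f$ are lifts of hyperbolic elements with multipliers $2^{\pm m}$, and both have translation number $k$. They are thus conjugate by a lift $h$ of a M\"obius transformation, as required.
\end{proof}

\begin{prop}\label{higher}
Let $\cP$ be a path component with Euler number $e$, and let $n$ be the least order of a Morse--Smale representation in $\cP$, taken over all markings. If $n\geq2$, then $n|e|=2g-2$ and $\cP$ contains a geometric representation into $G_n$.
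\end{prop}
\begin{proof}
Take a representation of order $n$ in $\cP$ in general position. By Proposition \ref{twist} its configuration $\bc$ is interlaced at every $i$, and $\cP=\cP(\bc)$.

\medskip
\textbf{Case 1: $r=1$ or $r=2m-1$.}
Here $n|e|=2g-2$. Take the symmetric normal form and choose the $a_i$ to commute with translation by $1/n$. Conjugating by $s\mapsto ns$ gives a configuration of order $1$ with Euler number $ne$. The terms of a standard realisation of the latter are Morse--Smale of order $1$. By Proposition \ref{one} and Theorem \ref{Goldman} they are joined by paths to Fuchsian representations. Lift these paths to paths of tuples in $\G$ and conjugate back. We obtain paths from the terms of a realisation of $\bc$ to geometric representations into $G_n$.

\medskip
\textbf{Case 2: $1<r<2m-1$.}
We show that this contradicts the minimality of $n$. Consider the points \eqref{normal} for the limiting choice
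\[t_3=0,\qquad t_{m+3}=1,\qquad t_l=\frac{r-1}{2m-2}\in(0,1)\ \text{ for the other $l\in[1,2m]$}.\]
Then $z_{3,j}=z_{2,j}$ and $z_{m+2,j+1}=z_{m+3,j}$, while all other consecutive pairs of chains interlace. Given a small $n$-periodic sequence $\eta=(\eta_j)$, displace both $z_{3,j}$ and $z_{m+2,j+k_3+1}$ by $\eta_j$, and extend this using $z_{l+2m,j}=z_{l,j+r}$.

For $i=3$ the conditions \eqref{maps} are then satisfied by a fixed translation, whatever the signs of the $\eta_j$. For $i\neq3$ they still involve only interlacing pairs, so they have smooth solutions depending continuously on $\eta$. This gives a connected family of configurations $\bc_\eta$, all of which are interlaced at $1$. When all $\eta_j$ are positive, \eqref{points} holds. By Lemma \ref{realise} we conclude that $\cP(\bc_\eta)=\cP$ for all small $\eta$.

Since $n\geq2$, we can choose all $\eta_j$ non-zero with $\eta_0>0>\eta_1$. Then $L_2=Z_2$ and $R_3=Z_3$ are disjoint, and two points of $R_3$ lie between the consecutive points $z_{2,0}$ and $z_{2,1}$ of $L_2$. Hence no pair of $n$-chains close to $(L_2,R_3)$ interlaces.

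Let $\rho_\nu$ be a standard realisation of this $\bc_\eta$. Its late terms lie in $\cP$ and are Morse--Smale of order $n$ for the marking $(a_2,\dots,a_m,h,a_1^{-1})$. With respect to this marking, the chains of $\bc(\rho_\nu)$ are the repelling points $x^\nu$ of $\psi_1$ and the attracting points $y^\nu$ of $\varphi_1=a_2\cdots a_mh_\nu$. By Lemma \ref{steep} they converge, as sets, to $\hat D_1^{-1}x=L_1$ and to $R_1$. The two chains that are compared at the second generator $a_3$ of this marking are
\[a_2x^\nu\longrightarrow L_2\qquad\text{and}\qquad a_4\cdots a_mh_\nu\,y^\nu=(a_2a_3)^{-1}y^\nu\longrightarrow R_3 .\]
For large $\nu$ they do not interlace, and this remains true after a small perturbation into general position. Proposition \ref{twist}(2) now gives a Morse--Smale representation in $\cP$ of order less than $n$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
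Let $\cP$ be a path component with Euler number $e$. By Theorem \ref{existMS} it contains a Morse--Smale representation, and we let $n$ be the least order of one. If $n=1$, then $\cP=\cP_e$ by Proposition \ref{one}. If $n\geq2$, then $n|e|=2g-2$ and $\cP$ contains a geometric representation into $G_n$ by Proposition \ref{higher}. This proves the first assertion.

If there is no $n\geq2$ with $n|e|=2g-2$, it follows that $\Rep_e(\Gamma,\Homeo)=\cP_e$. Otherwise there are at most $n^{2g}+1$ path components by Theorem \ref{Goldman}, and at least $n^{2g}+1$ connected components by Theorem \ref{Mann}. Both numbers therefore equal $n^{2g}+1$, and the two kinds of components coincide.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{zero} and \ref{smooth}]
The space $\Rep_0(\Gamma,\Homeo)$ is path connected and contains all actions by rotations. These are not all semi-conjugate, so no representation with $e=0$ is path-rigid. The case $e\neq0$ is the theorem of Mann and Wolff quoted in the introduction.

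Representations into $\PSL$ and $G_n$ are smooth, so every path component contains a smooth representation. By Theorems \ref{Mann} and \ref{main}, a representation with Euler number $e$ that is not semi-conjugate to a geometric one lies in $\cP_e$.
\end{proof}

\begin{rem}
The question in \cite{MW} is phrased for the character space, which is the largest Hausdorff quotient of the space of conjugacy classes. The finitely many components found above are open, closed and invariant under conjugation. They therefore descend bijectively to the connected components of the character space, and these are again path connected.
\end{rem}

It remains to decide whether the count in Theorem \ref{main} also holds for $\Rep(\Gamma,\Diff)$ with the $C^\infty$-topology. The conjugacies of Lemma \ref{conj} are rarely differentiable at periodic points, so a different argument would be needed. By Corollary \ref{smooth}, any further smooth components would have to be detected by an invariant that depends on the differentiable structure.

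\end{document}
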